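\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}

\title{Free energy and zero distribution of $\beta$-ensembles\\ with complex polynomial potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large $N$ limit of $\beta$-ensembles with a complex polynomial potential, for every $\beta>0$ and any number of cuts. For almost every potential, the free energy converges to the value predicted by the max-min problem for $S$-curves. The exceptional set cannot be omitted. The zeros of the partition function have a locally bounded limiting density in the space of potentials, which vanishes, up to a null set, precisely in the one cut case. We also prove that the eigenvalue moments and the zeros of the average characteristic polynomial follow the equilibrium measure of the $S$-curve, in the sense of convergence in measure.
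\end{abstract}

\section{Introduction}

This paper concerns the behavior as $N\to\infty$ of the oscillatory integral
\begin{equation}\label{ZN}
Z_N(t)=\int_{\Gamma^N}\prod_{j<l}(z_l-z_j)^\beta\prod_{j=1}^N e^{-\frac{\beta N}{2}V_t(z_j)}\,dz_j ,
\end{equation}
where $\beta>0$ and the potential is a complex polynomial of degree $d\ge3$,
\[
V_t(z)=\frac{z^d}{d}+\sum_{k=1}^{d-1}t_kz^k,\qquad t\in\C^{d-1}.
\]
Every polynomial of degree $d$ takes this form after rescaling $z$ and adding a constant.

The weight decays in the sectors $S_j=\{|\arg z-\frac{2\pi j}{d}|<\frac{\pi}{2d}\}$, $j=1,\dots,d$. We fix two different sectors. Let $\cT$ be the class of simple piecewise $C^1$ contours that run from the first sector to the second and coincide with their bisecting rays outside a compact set. In \eqref{ZN} we use a smooth contour $\Gamma\in\cT$. In each difference the earlier point on $\Gamma$ is subtracted from the later one, and its power is defined by continuity. Then $Z_N$ is an entire function that depends only on the class $\cT$, see Section \ref{sec:integral}. For $\Gamma=\R$ it is the usual partition function with interaction $\prod|z_l-z_j|^\beta$, continued to complex $t$.

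For a probability measure $\nu$ put
\[
E_t(\nu)=I(\nu)+\int\Re V_t\,d\nu,\qquad I(\nu)=\iint\log\frac1{|z-w|}\,d\nu(z)\,d\nu(w).
\]
Taking absolute values in \eqref{ZN} gives an upper bound for each contour. The best of these bounds involves
\begin{equation}\label{maxmin}
\cE(t)=\sup_{\Gamma\in\cT}\ \inf_{\supp\nu\subset\Gamma}E_t(\nu).
\end{equation}
Following Rakhmanov \cite{Rak}, Kuijlaars and Silva \cite{KS} showed that \eqref{maxmin} is attained by a so-called $S$-curve. Its equilibrium measure $\mu_t$ lives on finitely many analytic arcs, the cuts. See Bertola \cite{Ber} for another construction. The question is whether this bound gives the true size of $Z_N$, or whether further cancellation occurs. The prediction that complex matrix integrals are governed by such a measure goes back to David \cite{Dav}; see \cite{Kag} for recent work in physics.

For real potentials on $\R$ there is no cancellation, and the answer is classical \cite{BAG,Joh}. For complex potentials and $\beta=2$ one can use orthogonal polynomials. Their zeros follow $\mu_t$ by the theorem of Gonchar and Rakhmanov \cite{GR}, and Riemann--Hilbert methods give much finer information, see e.g.\ \cite{BBDY,BM}. These tools are not available for general $\beta$. The strongest result known to us is due to Guionnet, Kozlowski and Little \cite{GKL}. They obtain a complete asymptotic expansion of $\log Z_N$ when $\beta$ is an even integer and the potential is one cut regular.

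Our first result answers the question for all $\beta$ and any number of cuts. In all three theorems, $\beta>0$, $d\ge 3$ and the two sectors are arbitrary.

\begin{theorem}[Free energy]\label{thm1}
For Lebesgue almost every $t\in\C^{d-1}$ and every $\varepsilon>0$,
\begin{equation}\label{free}
\log|Z_N(t)|=-\frac\beta2N^2\cE(t)+O(N^{3/2+\varepsilon})\qquad\text{as }N\to\infty .
\end{equation}
Moreover $N^{-2}\log|Z_N|\to-\frac\beta2\cE$ in $L^1_{\rm loc}(\C^{d-1})$.
\end{theorem}

The number of cuts shows up in the zeros of $Z_N$, the Lee--Yang zeros of the model. Let $\sigma_N=\frac1{2\pi}\Delta\log|Z_N|$ be the area measure on the hypersurface $Z_N=0$, counted with multiplicity. We write $m_k(t)=\int z^k\,d\mu_t(z)$.

\begin{theorem}[Zeros of the partition function]\label{thm2}
\leavevmode
\begin{enumerate}
\item[\rm(a)] The function $-\cE$ is plurisubharmonic and has locally Lipschitz first derivatives, and $2\,\partial\cE/\partial t_k=m_k$ for $k=1,\dots,d-1$.
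\item[\rm(b)] The measures $N^{-2}\sigma_N$ converge vaguely to the measure with the locally bounded density $\varrho=-\frac{\beta}{4\pi}\Delta\cE$.
\item[\rm(c)] For almost every $t$, we have $\varrho(t)=0$ if and only if $\supp\mu_t$ is a single arc.
\end{enumerate}
\end{theorem}

As an example, take $V(z)=z^3/3+Kz$ with the sectors $S_1$ and $S_2$. After a rotation this is the cubic family of Huybrechs, Kuijlaars and Lejon \cite{HKL}, who proved that there are two cuts for $K>K^*\approx1.0005424$. It follows that zeros of $Z_N$ accumulate at each of these potentials, whatever the value of $\beta$. It also follows that \eqref{free} fails for some $t$, see Section \ref{sec:exceptional}.

Let $Z_N[f]$ be the integral \eqref{ZN} with an additional factor $f(z_1,\dots,z_N)$, and put $p_k=\sum_jz_j^k$. Where $Z_N(t)\ne0$, the average characteristic polynomial is
\[
P_N(z;t)=\frac1{Z_N(t)}Z_N\Big[\prod_{j=1}^N(z-z_j)\Big].
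\]
We denote its normalized zero counting measure by $\nu_{N,t}$.

\begin{theorem}[Eigenvalue distribution]\label{thm3}
The following limits hold in measure on every bounded set of parameters $t$.
\begin{enumerate}
\item[\rm(a)] $N^{-r}Z_N[p_{k_1}\cdots p_{k_r}]/Z_N\to m_{k_1}\cdots m_{k_r}$ for all $k_1,\dots,k_r\ge1$.
\item[\rm(b)] $\int f\,d\nu_{N,t}\to\int f\,d\mu_t$ for every bounded continuous function $f$ on $\C$.
\end{enumerate}
\end{theorem}

For $\beta=2$, Heine's formula shows that $P_N$ is the monic orthogonal polynomial for the weight $e^{-NV_t}$. Thus part (b) extends the Gonchar--Rakhmanov theorem for these weights to all $\beta$, with a weaker mode of convergence. We do not know whether the limits in Theorem \ref{thm3} hold almost everywhere, and we do not treat the lower order terms in \eqref{free}.

The proofs start from the contour used in \cite{HKL}: critical trajectories of a quadratic differential $-Q(z)\,dz^2$, continued analytically through the simple zeros of $Q$ by vertical trajectories. In \cite{HKL} such a contour is found for cubic and quintic potentials with one cut. We show that almost every potential has a contour of this form near its cuts. On it, the leading part of the phase of the integrand is constant near each cut. We cancel the remaining phase by inserting $\prod_jG(z_j)$, where $G$ is a polynomial of degree about $\sqrt N$. The loop equations then express the new integral through derivatives of $Z_N$ in $t$. Hence $Z_N$ cannot be small on a whole ball of radius $1/N$, and Theorem \ref{thm1} follows. No central limit theorem is needed.

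Several of the tools have earlier sources. Cancelling an oscillation with a polynomial is the idea of Stahl \cite{Sta} and of \cite{GR} for single integrals. The comparison with a positive measure on the $S$-curve is also made in \cite{GKL}, and our estimates for that measure follow \cite{BG,MMS}. Quadratic terms are linearized by Gaussian integrals in \cite{Shc}, and the algebraic reduction of moments by loop equations appears in \cite{Eyn}. The passage from a differential equation to a Cauchy transform follows \cite{BR}.

Section \ref{sec:prelim} contains the background. The three theorems are proved in Sections \ref{sec:proof1}, \ref{sec:proof2} and \ref{sec:proof3}.

\section{Preliminaries}\label{sec:prelim}

\subsection{$S$-curves in an external field}

We use the notation
\[
U^\nu(z)=\int\log\frac1{|z-w|}\,d\nu(w),\qquad C^\nu(z)=\int\frac{d\nu(w)}{z-w}.
\]
If $\mu,\nu$ are compactly supported probability measures of finite energy, then $I(\nu-\mu)\geq0$, with equality only for $\nu=\mu$. For compactly supported Lipschitz functions $f$ we have
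\begin{equation}\label{dirichlet}
\Big|\int f\,d(\nu-\mu)\Big|^2\le\frac1{2\pi}\|\nabla f\|_{L^2}^2\,I(\nu-\mu).
\end{equation}
A trajectory of $-Q(z)\,dz^2$ is a maximal arc, free of zeros of $Q$, on which $\Re\int^zQ^{1/2}$ is constant. On a vertical trajectory the imaginary part is constant.

We need the following result of \cite{KS}, which is also stated in \cite[Section 2.1]{HKL}.

\begin{theorem}\label{thmKS}
For each $t$ there is a connected finite union $\Gamma_0$ of $C^1$ arcs, extending to infinity in the two chosen sectors, that maximizes $\inf_{\supp\nu\subset\Gamma}E_t(\nu)$ over a family of sets $\Gamma$ that contains $\cT$. Let $\mu_t$ be the minimizer of $E_t$ on $\Gamma_0$. Then
\begin{equation}\label{defQ}
Q_t=\big(\tfrac12V_t'-C^{\mu_t}\big)^2
\end{equation}
is a polynomial of degree $2d-2$. The support of $\mu_t$ consists of finitely many trajectories of $-Q_t\,dz^2$ joining zeros of $Q_t$, and on these $d\mu_t=\pi^{-1}|Q_t|^{1/2}|dz|$.
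\end{theorem}

The measure $\mu_t$ does not depend on the choice of $\Gamma_0$, see \cite{KS}. Its potential is continuous. By the variational conditions there is a constant $\ell_t$ such that
\[
\varphi_t=2U^{\mu_t}+\Re V_t-\ell_t
\]
vanishes on $\supp\mu_t$ and is nonnegative on $\Gamma_0$. Expanding $I(\nu-\mu_t)$ gives
\begin{equation}\label{expand}
E_t(\nu)=E_t(\mu_t)+I(\nu-\mu_t)+\int\varphi_t\,d\nu,\qquad \ell_t=E_t(\mu_t)+I(\mu_t).
\end{equation}
Taking polynomial parts in \eqref{defQ}, we find
\begin{equation}\label{Qmoments}
Q_t(z)=\tfrac14V_t'(z)^2-\sum_{k=0}^{d-2}m_k(t)b_k(z),\quad\text{where}\quad
\frac{V_t'(z)-V_t'(w)}{z-w}=\sum_{k=0}^{d-2}b_k(z)w^k .
\end{equation}
Conversely, $t$ and the moments $m_k$ can be read off from the expansion of $Q_t^{1/2}$ at infinity. They are polynomials in the coefficients of $Q_t$.

Off the support, $\partial_z\varphi_t=\frac12V_t'-C^{\mu_t}$ is a single-valued branch of $Q_t^{1/2}$. It changes sign across each arc, that is,
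\begin{equation}\label{Sprop}
C^{\mu_t}_++C^{\mu_t}_-=V_t'\qquad\text{on }\supp\mu_t .
\end{equation}
This is the $S$-property. Two consequences will be used. First, the number of arcs of the support that end at a zero of $Q_t$ has the same parity as the multiplicity of that zero. Second, $\varphi_t$ continues harmonically across each arc as $-\varphi_t$. Therefore
\begin{equation}\label{boutroux}
2\Re\int_a^bQ_t^{1/2}dz=\pm\varphi_t(b)\pm\varphi_t(a)
\end{equation}
for any path and any continuous branch of the square root along it.

\begin{lemma}\label{lem:contour}
Let $t$ range over a bounded set. There are $R,C,c>0$, independent of $t$, such that $\supp\mu_t\subset\{|z|<R\}$ and $\Lip(U^{\mu_t})\le C$, and such that some contour $\Gamma_t\in\cT$ satisfies
\[
\supp\mu_t\subset\Gamma_t\subset\{\varphi_t\ge0\},\qquad
\varphi_t(z)\ge c|z|^d\quad\text{for }z\in\Gamma_t,\ |z|>R.
\]
Moreover $\cE(t)=E_t(\mu_t)$.
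\end{lemma}

\begin{proof}
Let $r$ be the largest modulus of a point of the support. Then $|m_k|\le r^k$. If $r$ is large, \eqref{Qmoments} gives $|Q_t|\ge cr^{2d-2}$ on $r/2\le|z|\le r$. The arcs end at zeros of $Q_t$, so one of them crosses this annulus and has mass at least $c'r^d$. Hence $r$ is bounded. By \eqref{defQ} and \eqref{Qmoments}, $C^{\mu_t}$ is then uniformly bounded. Thus $U^{\mu_t}$ is uniformly Lipschitz and $\ell_t$ is bounded.

It follows that $\varphi_t=\frac1d\Re z^d+O(|z|^{d-1})$ at infinity, with the corresponding estimate for the gradient. So for large $R$, the set $\{\varphi_t\ge0,\ |z|\ge R\}$ has $d$ components. Each contains a bisecting ray and meets $|z|=R$ in one arc. Take a path in $\Gamma_0$ between far points of the two sectors. Replace its excursions outside the disc by pieces of these arcs, attach the two rays, and erase loops. This gives a contour $\Gamma_t\in\cT$ in $\{\varphi_t\ge0\}$ with the stated growth.

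The minimizer $\nu$ of $E_t$ on $\Gamma_t$ satisfies $E_t(\nu)\le\cE(t)\le E_t(\mu_t)$, by the maximality of $\Gamma_0$. Now \eqref{expand} forces $\nu=\mu_t$, which proves the remaining claims.
\end{proof}

\subsection{Trajectories and periods of a quadratic differential}

For a polynomial $Q$, each trajectory is either unbounded or joins two zeros. There are finitely many trajectories of the second kind, and they form a graph without cycles; see \cite{Str} and \cite[Section 2.2]{HKL}. This implies that $Q_t$ determines $\mu_t$. The local part of the following argument is well known, compare \cite{MFR}.

\begin{lemma}\label{lem:unique}
If $\nu$ is a finite positive measure on $\C$ and $(\frac12V_t'-C^\nu)^2=Q_t$ almost everywhere, then $\nu=\mu_t$.
\end{lemma}

\begin{proof}
Since $C^\nu$ is locally bounded, $\nu$ has no atoms. Locally $\frac12V_t'-C^\nu=\partial_zu$, where $u$ is superharmonic and $\Delta u=-4\pi\nu$. Near a point with $Q_t\ne0$, use the coordinate $w=2\int^zQ_t^{1/2}$. There $\nabla u=(\pm1,0)$ almost everywhere. So $u$ is a concave function of $\Re w$ with slopes $\pm1$, and it has at most one corner. Thus $\nu$ is locally either zero or equal to $\pi^{-1}|Q_t|^{1/2}|dz|$ on one arc of a trajectory, across which $\partial_zu$ changes sign.

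Consequently $\nu$ is carried by whole trajectories, with this density. They are bounded, since $\nu$ is finite. As for $\mu_t$, the number of them that end at a zero has the parity of its multiplicity. The trajectories charged by exactly one of $\nu$ and $\mu_t$ therefore form a graph in which every vertex has even degree. Such a graph has a cycle unless it has no edges.
\end{proof}

Next let $Q=\frac14\prod_{j=1}^r(z-a_j)^{n_j}$ have degree $2d-2$, with distinct $a_j$. Join $a_1,\dots,a_r$ in this order by a simple arc, choose a branch of $Q^{1/2}$ on each piece, and put
\[
\omega_j=\int_{a_j}^{a_{j+1}}Q^{1/2}dz,\qquad j=1,\dots,r-1.
\]
For fixed multiplicities, these periods are locally holomorphic functions of $(a_1,\dots,a_r)$. We include a proof of the following standard fact.

\begin{lemma}\label{lem:periods}
The differentials $d\omega_1,\dots,d\omega_{r-1}$ are linearly independent over $\C$.
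\end{lemma}

\begin{proof}
Suppose that a tangent vector $(\dot a_j)$ annihilates all of them. This means that
\[
\int_{a_j}^{a_{j+1}}gQ^{1/2}dz=0\quad\text{for all }j,\qquad\text{where } g(z)=-\frac12\sum_l\frac{n_l\dot a_l}{z-a_l}.
\]
The function $y_j=Q^{-1/2}\int_{a_j}^zgQ^{1/2}$ is holomorphic near $a_j$ and solves $y'+\frac{Q'}{2Q}y=g$. By assumption it continues along the arc to $y_{j+1}$. So the equation has a solution that is holomorphic near the whole arc. The arc contains all singular points, and hence this solution is entire. It is bounded, since $g=O(1/z)$, and therefore constant. Then $g$ is a constant multiple of $Q'/Q$, so all $\dot a_j$ are equal. The common kernel thus has dimension at most one.
\end{proof}

\subsection{The integral}\label{sec:integral}

Let $\gamma$ parametrize a smooth contour $\Gamma\in\cT$ by arc length. The quotient $(\gamma(s)-\gamma(s'))/(s-s')$ is smooth, symmetric and nonzero on $\R^2$. Let $A(\gamma(s),\gamma(s'))$ be its continuous argument, with a fixed determination far out on the outgoing ray. In \eqref{ZN} we set
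\[
(z_l-z_j)^\beta=|z_l-z_j|^\beta e^{i\beta A(z_j,z_l)}.
\]
For even integers $\beta$ this is the ordinary power. Note that $dz=e^{iA(z,z)}|dz|$.

\begin{lemma}\label{lem:integral}
Let $f$ be a polynomial in $z_1,\dots,z_N$. Then $Z_N[f]$ is entire in $t$ and independent of $\Gamma$. For each $j$,
\begin{equation}\label{parts}
Z_N\Big[\partial_{z_j}f+f\sum_{l\ne j}\frac{\beta}{z_j-z_l}-\frac{\beta N}{2}V_t'(z_j)f\Big]=0 .
\end{equation}
\end{lemma}

\begin{proof}
Analyticity is clear. Consider a region of $\Gamma^N$ in which the order of the points is fixed. There the integrand $W$ of $Z_N[f]$ is the restriction of a holomorphic function. Since $\beta>0$, it vanishes on the boundary of the region and has integrable first derivatives. Integrating $\partial_{z_j}W$ gives \eqref{parts}.

Two smooth contours in $\cT$ are connected by a compactly supported smooth isotopy $\gamma_\tau$, because simple arcs in a disc with the same ends are isotopic. Along the isotopy,
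\[
\partial_\tau\Big(W\prod_l\gamma_\tau'(s_l)\Big)=\sum_j\partial_{s_j}\Big(W\,\partial_\tau\gamma_\tau(s_j)\prod_{l\ne j}\gamma_\tau'(s_l)\Big),
\]
and the right-hand side integrates to zero on each region.
\end{proof}

Using a fixed contour and $|z-w|\le(1+|z|)(1+|w|)$, we also obtain
\begin{equation}\label{crude}
|Z_N[f]|\le e^{C'N^2}\qquad\text{if }\ |f|\le\prod_j(C+|z_j|)^{C},
\end{equation}
uniformly for $t$ in a bounded set.

\subsection{Plurisubharmonic functions}

We use two classical facts. The first follows from \cite[Theorems 3.2.12 and 3.2.13]{H1}. The second is \cite[Theorem 4.4.5]{H2}.

\begin{lemma}\label{lem:psh}
Let $B$ be a ball in $\C^n$.
\begin{enumerate}
\item[\rm(a)] Let $F_N$ be holomorphic on $B$ with $|F_N|\le e^{CN^2}$. Suppose that $N^{-2}\log|F_N|$ converges in measure to a finite function $u$. Then $u$ agrees almost everywhere with a plurisubharmonic function, the convergence holds in $L^1_{\rm loc}$, and $\partial_kF_N/(N^2F_N)\to2\partial_ku$ in $L^1_{\rm loc}$.
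\item[\rm(b)] Let $u<1$ be plurisubharmonic on $B$ and zero at the center. Then the mean of $e^{-u}$ over the concentric ball of half the radius is bounded by a constant that depends only on $n$.
\end{enumerate}
\end{lemma}

\section{Proof of Theorem \ref{thm1}}\label{sec:proof1}

\subsection{Introduction}

We first single out the potentials for which a good contour exists.

\begin{definition}
The parameter $t$ is regular if all zeros of $Q_t$ are simple or double, and $\varphi_t\neq0$ at every double zero.
\end{definition}

For real potentials, genericity of regular behavior is due to Kuijlaars and McLaughlin \cite{KM}. Openness of regular regimes for complex potentials is studied in \cite{BBGMT}. We need the following statement.

\begin{lemma}\label{lem:generic}
Almost every $t\in\C^{d-1}$ is regular.
\end{lemma}

\begin{proof}
Suppose that $Q_t$ has $r=r_o+r_e$ distinct zeros, $r_o$ of odd and $r_e$ of even multiplicity. Number them so that $a_1,\dots,a_\kappa$ are those at which $\varphi_t=0$. The odd zeros lie in the support, so they are among these and $\kappa\ge r_o$. By \eqref{boutroux},
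\begin{equation}\label{cond1}
\Re\omega_1=\dots=\Re\omega_{\kappa-1}=0 .
\end{equation}
The branch $Q_t^{1/2}=\frac12V_t'-\frac1z+O(z^{-2})$ is analytic outside the arc from $a_1$ to $a_\kappa$. Shrinking a large circle onto this arc gives
\begin{equation}\label{cond2}
\sum_{j<\kappa}c_j\omega_j=-2\pi i,\qquad c_j\in\{0,\pm2\}.
\end{equation}
By Lemma \ref{lem:periods}, the equations \eqref{cond1} and \eqref{cond2} locally define a manifold of configurations $(a_1,\dots,a_r)$ of real dimension
\[
2r-\kappa=r_o+2r_e-(\kappa-r_o)\le2d-2 .
\]
Equality holds only if all zeros are simple or double and $\kappa=r_o$, that is, only if $t$ is regular. Now $t$ is a polynomial function of the $a_j$, and there are finitely many choices of multiplicities, of $\kappa$ and of the $c_j$. So the parameters that are not regular lie in countably many smooth images of manifolds of dimension at most $2d-3$.
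\end{proof}

In Sections \ref{sec:ext}--\ref{sec:loop} we fix a regular $t$ and drop it from the notation. Positive constants $c,C$ may depend on $t$ and $\beta$, and $N$ is large. Our goal is a lower bound for
\[
M_N(t,r)=\max_{|t'-t|\le r/N}|Z_N(t')| .
\]

\subsection{Lemma on analytic extensions}\label{sec:ext}

\begin{lemma}\label{lem:ext}
The support of $\mu$ consists of disjoint arcs $\gamma_1,\dots,\gamma_q$, whose endpoints are the $2q$ simple zeros of $Q$. There is a smooth contour $\Gamma\in\cT$ that contains these arcs, is analytic in a neighborhood of each of them, and satisfies $\varphi>0$ on $\Gamma\setminus\supp\mu$.
\end{lemma}

\begin{proof}
The support contains no double zero. An odd number of its arcs end at each simple zero. This number is one, since the support lies on the simple curve $\Gamma_t$ of Lemma \ref{lem:contour}. This proves the first claim.

Off the support we have $|\nabla\varphi|=2|Q|^{1/2}$, and by regularity this is nonzero wherever $\varphi=0$. Take a smooth function $\chi\ge0$ that vanishes to infinite order on $\supp\mu$, vanishes outside a large disc, and is positive elsewhere. The flow of $\chi\nabla\varphi$ fixes the support. It moves the rest of $\Gamma_t$ into $\{\varphi>0\}$ and keeps the curve simple.

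Near an endpoint $a$, a branch of $w=(2\int_a^zQ^{1/2})^{2/3}$ is a conformal coordinate in which the support is the negative axis and $\varphi=\pm\Re w^{3/2}$. The sign is $+$ because $\varphi$ is superharmonic. So the contour leaves $a$ through the sector $|\arg w|<\pi/3$. Inside this sector we replace a short initial piece by one that starts along the positive axis. That axis is a vertical trajectory, and it is the analytic continuation of the arc. Finally we smooth the remaining parts of the contour within the open set $\{\varphi>0\}$.
\end{proof}

We use this contour from now on. Choose disjoint closed analytic arcs $J_1,\dots,J_q\subset\Gamma$ that contain $\gamma_1,\dots,\gamma_q$ in their relative interiors, and let $J$ be their union. Then
\begin{equation}\label{outside}
\varphi(z)\ge c(1+|z|^d),\qquad z\in\Gamma\setminus J .
\end{equation}

\subsection{Lemma on the modulus}

Put
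\[
H=\prod_{j<l}|z_l-z_j|^\beta\prod_je^{-\frac{\beta N}2\Re V(z_j)},\qquad Z_N^+=\int_{\Gamma^N}H\prod_j|dz_j| .
\]
Let $\mathbb P$ be the probability measure on $\Gamma^N$ with density $H/Z_N^+$, and let $\mathbb E$ be its expectation. For a configuration $(z_1,\dots,z_N)$, let $\nu$ be the average of the uniform probability measures on the circles $|z-z_j|=1/N$. Define
\[
X=\sum_j\delta_{z_j}-N\mu,\qquad \cD=N^2I(\nu-\mu)+N\sum_j\varphi(z_j),
\]
and write $X(f)=\int f\,dX$. Both terms of $\cD$ are nonnegative.

\begin{lemma}\label{lem:modulus}
\leavevmode
\begin{enumerate}
\item[\rm(a)] $\log Z_N^+=-\frac\beta2N^2\cE+O(N\log N)$ and $\mathbb E\,e^{\beta\cD/4}\le e^{CN\log N}$.
\item[\rm(b)] There is an event $\mathcal G$ of probability at least $1-e^{-N}$ on which $|X(f)|\le C\Lip(f)\sqrt{N\log N}$ for all Lipschitz functions $f$ on $\C$.
\item[\rm(c)] $\mathbb P(J^N)\ge1-e^{-cN}$.
\end{enumerate}
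\end{lemma}

\begin{proof}
(a) Each circle has energy $\log N$. By superharmonicity, the mutual energy of two circles is at most $\log\frac1{|z_j-z_l|}$. Since $U^\mu$ is Lipschitz, we get
\begin{align*}
\sum_{j\ne l}\log\frac1{|z_j-z_l|}&\ge N^2I(\nu)-N\log N\\
&\ge N^2I(\nu-\mu)+2N\sum_jU^\mu(z_j)-N^2I(\mu)-CN\log N .
\end{align*}
Adding $N\sum_j\Re V(z_j)$ and using $\ell-I(\mu)=\cE$ gives
\[
H\le\exp\Big(-\frac\beta2(N^2\cE+\cD)+CN\log N\Big).
\]
By \eqref{outside}, the integral of $e^{-\beta\cD/4}$ over $\Gamma^N$ is at most $C^N$. In the other direction, $\mu$ has a bounded density, so Jensen's inequality gives
\[
Z_N^+\ge C^{-N}\exp\int\log H\,d\mu^{\otimes N}\ge\exp\Big(-\frac\beta2N^2\cE-CN\Big).
\]
These estimates prove (a).

(b) Let $\mathcal G=\{\cD\le C_1N\log N\}$. For large $C_1$ it has the stated probability, by (a) and Markov's inequality. Since $X(1)=0$, we may assume that $f(0)=0$. Let $\chi$ be a smooth cutoff function that equals one on a large disc. By \eqref{dirichlet},
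\[
|X(\chi f)|\le C\Lip(f)(1+\sqrt{\cD}).
\]
By \eqref{outside}, $|X((1-\chi)f)|\le C\Lip(f)\cD/N$. This proves (b).

(c) Fix points $z_1,\dots,z_{N-1}$ that can be completed to a configuration in $\mathcal G$. All points of such a configuration have modulus $O(\log N)$, by \eqref{outside}. The conditional density of $z_N$ is proportional to
\[
W(z)=e^{-\frac{\beta N}2\Re V(z)}\prod_{j<N}|z-z_j|^\beta .
\]
Let $\eta>0$ be the distance from $\Gamma\setminus J$ to $\supp\mu$. For $z\in\Gamma\setminus J$, apply (b) to $f(w)=\log\max(|z-w|,\eta)$. This gives, uniformly in $z$,
\[
\log W(z)\le-\frac{\beta N}2(\ell+\varphi(z))+o(N).
\]
Applying (b) to $U^\mu$ and using Jensen's inequality, we find
\[
\log\int_\Gamma W|dz|\ge-C-\beta\sum_{j<N}U^\mu(z_j)-\frac{\beta N}2\int\Re V\,d\mu=-\frac{\beta N}2\ell+o(N).
\]
By \eqref{outside}, the conditional probability that $z_N\notin J$ is at most $e^{-cN}$. Part (c) follows by symmetry and a union bound.
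\end{proof}

If $|t'-t|\le5/N$, then $|V_{t'}-V_t|\le C(1+\varphi)/N$ on $\Gamma$. Replacing $t$ by $t'$ therefore multiplies $H$ by at most $e^{CN+C\cD/N}$. The same bound holds for $\prod_j|z-z_j|$ when $z$ is fixed. So part (a) gives
\begin{equation}\label{upper}
M_N(t,5)+\Big|Z_N\Big[\prod_j(z-z_j)\Big]\Big|\le\exp\Big(-\frac\beta2N^2\cE(t)+CN\log N\Big),
\end{equation}
where $C$ may depend on $z$.

\subsection{Lemma on the phase}

The next lemma is the main step of the proof.

\begin{lemma}\label{lem:phase}
Let $n=\lceil\sqrt N\log^4N\rceil$. There is a polynomial $G$ of degree at most $n$ such that
\[
\max_{|z|=1}|G(z)|\le e^{Cn},\qquad
\Big|Z_N\Big[\prod_jG(z_j)\Big]\Big|\ge e^{-C\log^3N}Z_N^+ .
\]
\end{lemma}

\begin{proof}
We have $Z_N[f]=Z_N^+\,\mathbb E[e^{i\Theta}f]$, with
\[
\Theta=\beta\sum_{j<l}A(z_j,z_l)+\sum_jA(z_j,z_j)-\frac{\beta N}2\sum_j\Im V(z_j).
\]
Substituting $\sum_j\delta_{z_j}=X+N\mu$, we obtain
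\begin{equation}\label{Theta}
\Theta=\frac\beta2\iint A\,dX\,dX+\sum_jh(z_j)+\text{const},
\end{equation}
where
\[
h(z)=\frac{\beta N}2h_0(z)+\Big(1-\frac\beta2\Big)A(z,z),\qquad
h_0(z)=2\int A(z,w)\,d\mu(w)-\Im V(z).
\]
The kernel $A$ is real analytic on $J\times J$, because $J$ consists of analytic arcs.

\medskip
\emph{Step 1: the linear term.} Along the contour, $\partial_sA(\gamma(s),w)=\Im\frac{\gamma'(s)}{\gamma(s)-w}$. At interior points of the support, the Plemelj formula and \eqref{Sprop} give
\[
\frac{d}{ds}h_0(\gamma(s))=\Im\Big(\gamma'(s)\big(C^\mu_++C^\mu_--V'\big)(\gamma(s))\Big)=0 .
\]
By analyticity, $h_0$ is a real constant on each of the extended arcs $J_1,\dots,J_q$. Hence $e^{-ih}$ extends holomorphically to a neighborhood $U$ of $J$ in $\C$, with a bound that is independent of $N$.

\medskip
\emph{Step 2: the quadratic term.} Expand $\frac\beta2A$, on each product of two arcs of $J$, in a double Chebyshev series in the rescaled arc length parameters. We regard a Chebyshev polynomial on one arc as zero near the other arcs. There is $\rho>1$ such that the coefficient $\alpha$ of a product $T(z)T'(w)$ of degrees $m,m'$ is $O(\rho^{-m-m'})$. After shrinking $U$, each $T$ of degree $m$ is holomorphic on $U$ and bounded by $\rho^{m/4}$. Use the identity
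\[
\alpha X(T)X(T')=\frac\alpha4\big(X(T+T')^2-X(T-T')^2\big),
\]
and list the functions $\frac12|\alpha|^{1/2}(T\pm T')$ as $\psi_1,\psi_2,\dots$ in order of increasing $m+m'$. They are real on $J$, and
\begin{equation}\label{psi}
\sup_U|\psi_k|\le Ce^{-c\sqrt k}.
\end{equation}
Put $y_k=X(\psi_k)$. The total variation of $X$ is at most $2N$. So there are $K=O(\log^2N)$ and signs $\epsilon_k$ such that
\begin{equation}\label{squares}
\frac\beta2\iint A\,dX\,dX=\sum_{k=1}^K\epsilon_ky_k^2+O(1/N)\qquad\text{on }J^N .
\end{equation}

Multiply the $\psi_k$ by a fixed cutoff function that is supported in $U$ and equals one near $J$. Lemma \ref{lem:modulus}(b), \eqref{psi} and Cauchy's estimate then show that $\sum_ky_k^2\le CN\log N$ on $\mathcal G\cap J^N$. The probability of this event tends to one. With $\delta=1/(N\log^2N)$, it follows from \eqref{Theta} and \eqref{squares} that
\begin{equation}\label{cancel}
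\Big|\mathbb E\Big[\mathbf 1_{J^N}e^{i\Theta}\prod_je^{-ih(z_j)}\prod_{k=1}^Ke^{-(\delta+i\epsilon_k)y_k^2}\Big]\Big|\to1 .
\end{equation}

\medskip
\emph{Step 3: passing to a product.} For $\zeta=\delta\pm i$ and real $y$,
\[
e^{-\zeta y^2}=\int_\R\frac{e^{-\xi^2/(4\zeta)}}{\sqrt{4\pi\zeta}}\,e^{i\xi y}\,d\xi .
\]
The kernel has modulus at most $e^{-\delta\xi^2/8}$, so its $L^1$ norm is at most $N$. Let $\Xi=\sqrt N\log^3N$. The $L^1$ norm of the kernel on $|\xi|>\Xi$ is at most $Ne^{-(\log^4N)/16}$. Insert this representation for each of the $K$ factors in \eqref{cancel}. The vectors $\xi\notin[-\Xi,\Xi]^K$ contribute at most
\[
KN^Ke^{-(\log^4N)/16}=o(1).
\]
Hence there is $\xi\in[-\Xi,\Xi]^K$ such that the function $F=\exp(-ih+i\sum_k\xi_k\psi_k)$ satisfies
\begin{equation}\label{Fbound}
\Big|\mathbb E\Big[\mathbf 1_{J^N}e^{i\Theta}\prod_jF(z_j)\Big]\Big|\ge\tfrac12N^{-K}.
\end{equation}
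We have $|F|=1$ on $J$. By Step 1 and \eqref{psi}, $F$ is holomorphic on $U$ and $|F|\le e^{C\Xi}$ there.

\medskip
\emph{Step 4: passing to a polynomial.} The set $J$ is a finite union of disjoint arcs, so its complement is connected. By the Bernstein--Walsh theorem \cite[Chapter IV]{Wal}, there are $C$ and $\theta<1$, depending only on $J$ and $U$, and a polynomial $G$ of degree at most $n$, such that
\[
\max_J|G-F|\le C\theta^n\sup_U|F|\le e^{-cn}.
\]
The last inequality holds because $n\ge\Xi\log N$. Replacing $F$ by $G$ changes the expectation in \eqref{Fbound} by at most $2Ne^{-cn}=o(N^{-K})$.

Bernstein's growth lemma gives $|G(z)|\le(C(1+|z|))^n$ on $\C$, which is the first claim. Together with \eqref{outside}, it also gives $|G|\le e^{Cn\varphi}$ on $\Gamma\setminus J$. Thus $\prod_j|G(z_j)|\le2e^{Cn\cD/N}$ on all of $\Gamma^N$. By Lemma \ref{lem:modulus}(a) and H\"older's inequality,
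\[
\mathbb E\prod_j|G(z_j)|^2\le4\big(\mathbb E\,e^{\beta\cD/4}\big)^{8Cn/(\beta N)}\le e^{C'n\log N}.
\]
By Lemma \ref{lem:modulus}(c) and the Cauchy--Schwarz inequality, the complement of $J^N$ contributes at most $e^{-cN}$ to $\mathbb E[e^{i\Theta}\prod_jG(z_j)]$. This expectation therefore has modulus at least $\frac14N^{-K}$.
\end{proof}

\subsection{Lemma on the loop equations}\label{sec:loop}

\begin{lemma}\label{lem:loop}
For every polynomial $G$ of degree at most $n$, where $1\le n\le N$,
\[
\Big|Z_N\Big[\prod_jG(z_j)\Big]\Big|\le N^{CNn}\Big(\max_{|z|=1}|G|\Big)^NM_N(t,1).
\]
\end{lemma}

\begin{proof}
Apply \eqref{parts} to $z_j^mf$ with $m\ge0$, and sum over $j$. With $p_0=N$, this gives the loop equation
\begin{multline}\label{loop}
Z_N\Big[\Big(p_{m+d-1}+\sum_{k=1}^{d-1}kt_kp_{m+k-1}\Big)f\Big]\\
=\frac1NZ_N\Big[f\sum_{a=0}^{m-1}p_ap_{m-1-a}+\Big(\frac2\beta-1\Big)mp_{m-1}f+\frac2\beta\sum_jz_j^m\partial_{z_j}f\Big].
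\end{multline}
Note that $\sum_jz_j^m\partial_{z_j}p_k=kp_{k+m-1}$. Call $k_1+\dots+k_r$ the weight of the monomial $p_{k_1}\cdots p_{k_r}$. We claim that every monomial $g$ of weight $D\le N^2$ satisfies
\begin{equation}\label{monomial}
|Z_N[g]|\le(CN^2)^DM_N(t,1).
\end{equation}
If $g=p_1^{\alpha_1}\cdots p_{d-2}^{\alpha_{d-2}}$, then $Z_N[g]=(-\frac2{\beta N})^{|\alpha|}\partial_t^\alpha Z_N$. In that case \eqref{monomial} follows from Cauchy's estimate and $\alpha!\le N^{2D}$. Otherwise $g=p_{m+d-1}f$ for some $m\ge0$ and some monomial $f$. Then \eqref{loop} expresses $Z_N[g]$ through monomials of smaller weight, and the absolute values of the coefficients add up to at most $CN^2$. So \eqref{monomial} follows by induction on $D$.

Now write $G(z)=g_0\prod_l(z-w_l)$. The $k$th elementary symmetric function is a signed average of monomials of weight $k$ in the power sums, one for each permutation of $k$ elements. Hence $\prod_j(z_j-w)$ is a combination of monomials of weight at most $N$, with coefficients of total modulus at most $(1+|w|)^N$. It follows that $\prod_jG(z_j)$ is a combination of monomials of weight at most $Nn$, with coefficients of total modulus at most
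\[
\Big(|g_0|\prod_l(1+|w_l|)\Big)^N\le\Big(2^n\max_{|z|=1}|G|\Big)^N .
\]
Here we used Jensen's formula. Now apply \eqref{monomial}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

\begin{proof}
Combine Lemmas \ref{lem:modulus}(a), \ref{lem:phase} and \ref{lem:loop} with \eqref{upper}. For every regular $t$ we obtain
\begin{equation}\label{MN}
\log M_N(t,r)=-\frac\beta2N^2\cE(t)+O(N^{3/2}\log^5N),\qquad 1\le r\le5 .
\end{equation}
It remains to pass from the maximum over a small ball to the value at its center. The constants in \eqref{MN} need not be uniform in $t$.

Fix a ball $B\subset\C^{d-1}$, put $L_N=N^{3/2}\log^6N$, and let
\[
\Omega_N=\{t\in B:\ M_N(t,5)<e^{L_N}M_N(t,1)\}.
\]
By \eqref{MN}, every regular $t\in B$ lies in $\Omega_N$ for all large $N$.

Let $s\in\Omega_N$, and let $s^*$ be a point at which the maximum $M_N(s,1)$ is attained. Apply Lemma \ref{lem:psh}(b) to $L_N^{-1}\log|Z_N/Z_N(s^*)|$ on the ball with center $s^*$ and radius $4/N$. By Markov's inequality,
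\[
\log|Z_N(t)|\ge\log M_N(s,1)-2L_N\log N
\]
on the ball $|t-s|\le1/N$, outside a subset of relative measure at most $CN^{-2}$. This $C$ depends only on $d$. For $t$ in the same ball we also have
\[
M_N(t,1)\le M_N(s,5)<e^{L_N}M_N(s,1).
\]

Let $s$ run through a maximal $1/N$-separated subset of $\Omega_N$. The corresponding balls cover $\Omega_N$ and have bounded total volume. So, outside a set of measure $O(N^{-2})$, every $t\in\Omega_N$ satisfies
\[
\log M_N(t,1)-3L_N\log N\le\log|Z_N(t)|\le\log M_N(t,1).
\]
The Borel--Cantelli lemma, Lemma \ref{lem:generic} and \eqref{MN} now give \eqref{free} for almost every $t$, with error $O(N^{3/2}\log^7N)$. Convergence in $L^1_{\rm loc}$ follows from \eqref{crude} and Lemma \ref{lem:psh}(a).
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec:proof2}

\subsection{Lemma on the energy}

Theorem \ref{thm1} will give an upper bound for the Laplacian of $\cE$. The max-min problem gives a lower bound for its Hessian.

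\begin{lemma}\label{lem:semiconvex}
For every bounded set of parameters $t$, there are $c,C>0$ such that
\[
\cE(t')\ge\cE(t)+\Re\sum_{k=1}^{d-1}(t_k'-t_k)m_k(t)-C|t'-t|^2\qquad\text{whenever }|t'-t|\le c .
\]
\end{lemma}

\begin{proof}
Let $\nu$ minimize $E_{t'}$ on the contour $\Gamma_t$ of Lemma \ref{lem:contour}. By \eqref{maxmin} and \eqref{expand},
\[
\cE(t')\ge E_{t'}(\nu)=\cE(t)+I(\nu-\mu_t)+\int\varphi_t\,d\nu+\Re\sum_k(t_k'-t_k)\int z^kd\nu .
\]
Split $z^k$ with a cutoff function that equals one on $|z|\le R$. By \eqref{dirichlet} and Lemma \ref{lem:contour},
\[
\Big|\int z^kd\nu-m_k(t)\Big|\le C\,I(\nu-\mu_t)^{1/2}+C\int\varphi_t\,d\nu .
\]
For small $|t'-t|$, the contribution of the last term is absorbed by $\int\varphi_t\,d\nu$. Completing the square in $I(\nu-\mu_t)^{1/2}$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm2} (a) and (b)}

\begin{proof}
On a small ball, the function $\cE+C|t|^2$ has a supporting affine function at every point, by Lemma \ref{lem:semiconvex}. So it is convex, and in particular $\cE$ is continuous. Theorem \ref{thm1} then shows that $-\cE$ is plurisubharmonic, and hence $\Delta\cE\le0$.

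The distributional Hessian of $\cE+C|t|^2$ is thus positive semidefinite, with a trace that is bounded above. Therefore it is bounded, and $\nabla\cE$ is locally Lipschitz. Lemma \ref{lem:semiconvex} identifies the gradient. This proves (a). Part (b) follows by applying $\frac1{2\pi}\Delta$ to the $L^1_{\rm loc}$ limit in Theorem \ref{thm1}, since the measures $\sigma_N$ are positive.
\end{proof}

\subsection{Proof of Theorem \ref{thm2} (c)}

\begin{proof}
By (a) and \eqref{Qmoments}, the map $t\mapsto Q_t$ is locally Lipschitz. So it has a real linear differential $L$ at almost every point. This differential is injective, since $t$ is a polynomial function of $Q_t$.

The complex Hessian of $\cE$ is semidefinite and has entries $\frac12\partial m_k/\partial\bar t_l$. Thus, almost everywhere, $\varrho(t)=0$ if and only if all these entries vanish. By \eqref{Qmoments} and the remark that follows it, this holds if and only if $L$ is complex linear.

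Let $\Sigma_q$ be the set of $t$ for which $Q_t$ has $2q$ simple and $d-1-q$ double zeros. Almost every $t$ is regular, is a point of differentiability, and is a density point of the set $\Sigma_q$ that contains it. Fix such a $t$. By Lemma \ref{lem:ext}, the number of cuts is $q$.

The polynomials near $Q_t$ with the same multiplicities and leading coefficient form a complex manifold of dimension $d-1+q$. Since $t$ is a density point, $L$ maps into its tangent space. Number the simple zeros first, and let $Y$ be the common kernel of $d\omega_1,\dots,d\omega_{2q-1}$ in this tangent space. By Lemma \ref{lem:periods},
\[
\dim_\C Y=d-q .
\]
By \eqref{boutroux}, these $2q-1$ periods are purely imaginary on $\Sigma_q$. So the maps $d\omega_j\circ L$ take purely imaginary values.

If $L$ is complex linear, these maps must vanish. Then $L$ maps $\C^{d-1}$ injectively into $Y$, which forces $q=1$.

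Conversely, let $q=1$. By \eqref{cond2}, $\omega_1$ is constant on $\Sigma_1$ near $t$. So $L$ maps into $Y$, and it is onto by a dimension count. Its inverse is the restriction to $Y$ of the differential of the holomorphic map $Q\mapsto t$. Hence $L$ is complex linear.
\end{proof}

\subsection{The exceptional set}\label{sec:exceptional}

Let $d=3$ and take the sectors $S_1,S_2$. Let $\Omega$ be the set of $t$ for which $Q_t$ has four simple zeros. It is open, since $Q_t$ is continuous in $t$. By \cite[Theorem 1.1(c)]{HKL}, it contains $(K,0)$ for all $K>K^*$. By Theorem \ref{thm2}, every ball in $\Omega$ contains zeros of $Z_N$ for all large $N$. So, for each $m$, the open set
\[
\bigcup_{N\ge m}\{t\in\Omega:\ |Z_N(t)|<e^{-N^3}\}
\]
is dense in $\Omega$. By Baire's theorem, $\liminf N^{-2}\log|Z_N(t)|=-\infty$ on a dense subset of $\Omega$. Thus ``almost every'' cannot be replaced by ``every'' in Theorem \ref{thm1}, for any $\beta$.

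\section{Proof of Theorem \ref{thm3}}\label{sec:proof3}

\subsection{Proof of Theorem \ref{thm3} (a)}

\begin{proof}
Put $\hat p_k=p_k/N$ and fix a ball $B$ of parameters. Suppose that $f$ is a monomial in the $\hat p_k$ for which $Z_N[f]/Z_N$ converges in measure on $B$ to a bounded function $g$. This holds for $f=1$.

Choose a constant $\lambda>1+\sup_B|g|$, and let $F_N=Z_N[f+\lambda]$. By Theorem \ref{thm1}, $N^{-2}\log|F_N|\to-\frac\beta2\cE$ in measure. Then \eqref{crude}, Lemma \ref{lem:psh}(a) and Theorem \ref{thm2}(a) give
\[
\frac{Z_N[(f+\lambda)\hat p_k]}{F_N}=-\frac{2}{\beta N^2}\frac{\partial_{t_k}F_N}{F_N}\to m_k,\qquad 1\le k\le d-1 .
\]
For $f=1$ this says that $Z_N[\hat p_k]/Z_N\to m_k$. For general $f$, we multiply by $F_N/Z_N\to g+\lambda$ and subtract, and find that $Z_N[f\hat p_k]/Z_N\to gm_k$. By induction, part (a) holds for all monomials in $\hat p_1,\dots,\hat p_{d-1}$.

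For the other monomials we use induction on the weight. Divide \eqref{loop} by $NZ_N$. The last two terms on its right-hand side become $O(1/N)$ times normalized integrals of monomials of smaller weight, so they tend to zero. The rest has the same form as the relations
\[
m_{n+d-1}+\sum_{k=1}^{d-1}kt_km_{n+k-1}=\sum_{a=0}^{n-1}m_am_{n-1-a},\qquad n\ge0,
\]
which say that the expansion of \eqref{defQ} at infinity has no negative powers. This completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm3} (b)}

\begin{proof}
Let $\Psi_N(z,t)=Z_N[\prod_j(z-z_j)]=Z_N(t)P_N(z;t)$, which is entire in $(z,t)$. By \eqref{upper},
\[
\limsup_{N\to\infty}N^{-2}\log|\Psi_N(z,t)|\le-\frac\beta2\cE(t)
\]
for every $z$ and every regular $t$. By P\'olya's inequality for monic polynomials, the set of $z$ with $|P_N(z;t)|\le N^{-N}$ has area at most $\pi N^{-2}$. Together with Theorem \ref{thm1}, this shows that $N^{-2}\log|\Psi_N|\to-\frac\beta2\cE(t)$ locally in measure in $(z,t)$. By \eqref{crude} and Lemma \ref{lem:psh}(a),
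\begin{equation}\label{gradPsi}
-\frac2{\beta N^2}\frac{\partial_{t_k}\Psi_N}{\Psi_N}\to m_k(t)\qquad\text{in }L^1_{\rm loc}(\C\times\C^{d-1}).
\end{equation}

Apply \eqref{parts} to $f=\prod_{l\ne j}(z-z_l)$ and sum over $j$. Use the identity
\[
\sum_{j\ne l}\frac{1}{(z-z_j)(z_j-z_l)}=\frac12\sum_{j\ne l}\frac1{(z-z_j)(z-z_l)}
\]
and the polynomials $b_k$ from \eqref{Qmoments}. The result is
\begin{equation}\label{ode}
\frac{\Psi_N''}{N^2\Psi_N}-V_t'\frac{\Psi_N'}{N\Psi_N}+b_0-\frac2{\beta N^2}\sum_{k=1}^{d-2}b_k\frac{\partial_{t_k}\Psi_N}{\Psi_N}=0,
\end{equation}
where primes denote derivatives in $z$.

Every subsequence has a further subsequence along which \eqref{gradPsi} holds almost everywhere. It suffices to show that, along the latter, $\nu_{N,t}\to\mu_t$ for almost every $t$. So fix $t$ such that \eqref{gradPsi} holds for almost every $z$, and such that $Z_N(t)\ne0$ for large $N$. Let $\nu$ be any vague limit point of $\nu_{N,t}$, and pass to a subsequence that converges to it.

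We have
\[
\frac{\Psi_N'}{N\Psi_N}=C^{\nu_{N,t}}\to C^\nu\qquad\text{in }L^1_{\rm loc}(\C).
\]
Indeed, for any disc $D$, the map $w\mapsto1/(\cdot-w)$ from $\C$ to $L^1(D)$ is continuous and vanishes at infinity. If $\zeta_1,\dots,\zeta_N$ are the zeros of $P_N$, then
\[
\frac{\Psi_N''}{N^2\Psi_N}=(C^{\nu_{N,t}})^2-\frac1{N^2}\sum_j\frac1{(z-\zeta_j)^2}.
\]
The last term tends to zero locally in measure, because the integral over $D$ of its modulus to the power $2/3$ is $O(N^{-1/3})$. Letting $N\to\infty$ in \eqref{ode}, we obtain
\[
(C^\nu)^2-V_t'C^\nu+\sum_{k=0}^{d-2}m_k(t)b_k=0\qquad\text{almost everywhere}.
\]
By \eqref{Qmoments}, this says that $(\frac12V_t'-C^\nu)^2=Q_t$. Lemma \ref{lem:unique} gives $\nu=\mu_t$. So $\nu_{N,t}$ converges vaguely to $\mu_t$. Since $\mu_t$ is a probability measure, the convergence holds against all bounded continuous functions.
\end{proof}

\end{document}
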